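\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\dbar}{\overline\partial}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[On the Calder\'on problem for complex conductivities]{On the Calder\'on
problem for complex conductivities in the plane and unique continuation for
solutions of the conductivity equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Calder\'on problem for the equation $\diver(\gamma\nabla u)=0$
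in the plane, where $\gamma$ is a scalar complex-valued function with positive
real part. We prove that $\gamma$ is not determined by the full
Dirichlet-to-Neumann map, even if it is H\"older continuous with every exponent
less than $1/2$, equals $1$ outside a small disk, and is arbitrarily close to
$1$. Thus the Astala--P\"aiv\"arinta uniqueness theorem does not extend to
complex conductivities. We also find the exact regularity needed for unique
continuation: it holds for all complex conductivities of class $C^\alpha$ if
and only if $\alpha\geqslant1/2$.
\end{abstract}

\maketitle

\section{Introduction and description of main result}
\label{s:intro}

Let $G$ be a bounded domain in $\mathbb C$. By a \emph{conductivity} in $G$ we
mean a \emph{complex-valued} function $\gamma\in L^\infty(G)$ such that
$\re\gamma\geqslant c$ almost everywhere, for some $c>0$. A function $u\in
W^{1,2}_{\rm loc}(G)$ is called \emph{$\gamma$-harmonic} if it is a weak
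solution of the equation
\begin{equation}\label{eq-cond}
\diver(\gamma\nabla u)=0.
\end{equation}
Real conductivities describe direct currents. Complex ones describe alternating
currents, which are the currents used in electrical impedance tomography. In
that case $\re\gamma$ is the electric conductivity, and the imaginary part of
$\gamma$ is the permittivity multiplied by the frequency.

By the Lax--Milgram lemma, for every $\varphi\in W^{1,2}(G)$ there is a unique
$\gamma$-harmonic function $u_\varphi\in\varphi+W^{1,2}_0(G)$.

\begin{definition}
The Dirichlet-to-Neumann map $\Lambda_\gamma$ is defined by the bilinear form
\begin{equation}\label{eq-dn}
\langle\Lambda_\gamma\varphi,\varphi_1\rangle=
\int_G\gamma\,\nabla u_\varphi\cdot\nabla\varphi_1\,dm_2,
\qquad \varphi,\varphi_1\in W^{1,2}(G)/W^{1,2}_0(G).
\end{equation}
\end{definition}

If $G$ is a Lipschitz domain, this is the usual map which takes the boundary
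voltage $u|_{\partial G}$ to the boundary current $\gamma\partial_\nu u$. The
following question goes back to Calder\'on \cite{Cal}.

\begin{problem}\label{prob-cal}
Does $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$ imply $\gamma_1=\gamma_2$?
\end{problem}

For real conductivities the planar problem is completely solved. After the works
of Nachman \cite{Nac} and of Brown and Uhlmann \cite{BU}, who assumed two and
one Sobolev derivatives respectively, Astala and P\"aiv\"arinta \cite{AP} removed
all smoothness assumptions.

\begin{atheorem}\label{thm-ap}
Let $G$ be simply connected and let $\gamma_1,\gamma_2$ be real conductivities
in $G$. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\end{atheorem}

Real H\"older continuous conductivities are even determined in a stable way
\cite{BFR}. These results rest on the theory of quasiregular mappings, which does
not apply when $\gamma$ is complex. In the complex case Francini \cite{Fra}
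proved uniqueness for twice differentiable conductivities with small imaginary
part, and the smallness condition was removed by the method of Bukhgeim
\cite{Buk}. The best general result known to us is due to Lakshtanov, Tejero and
Vainberg \cite{LTV}.

\begin{atheorem}\label{thm-ltv}
Let $G$ be a simply connected Lipschitz domain and let $\gamma_1,\gamma_2$ be
complex Lipschitz conductivities in $G$. If
$\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\end{atheorem}

There are also results for conductivities that are piecewise constant on a known
partition \cite{BF}. To the best of our knowledge, Problem~\ref{prob-cal} has
remained open for bounded complex conductivities, and even for H\"older
continuous ones close to a constant. The counterexamples that we know in the
plane use matrix-valued or degenerate coefficients, see \cite{ALP} and the
references there.

The next question turns out to be closely related to Problem~\ref{prob-cal}.

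\begin{problem}\label{prob-ucp}
For which $\gamma$ does every $\gamma$-harmonic function that vanishes on a
nonempty open set vanish identically?
\end{problem}

In the plane every real conductivity has this \emph{unique continuation
property}, see \cite{AM}. In higher dimensions it fails for some H\"older
continuous matrix coefficients \cite{Pli,Mil}. In the plane it fails for some
systems with bounded measurable coefficients \cite{IVV}.

Our main result, Theorem~\ref{thm-main} in Section~\ref{s:aux}, answers
Problem~\ref{prob-cal} in the negative: \emph{for every $\alpha<1/2$, every
$C^\alpha$-neighborhood of the constant $1$ contains a continuum of complex
conductivities with the same Dirichlet-to-Neumann map}. In
Theorem~\ref{thm-ucp} we solve Problem~\ref{prob-ucp} in the H\"older scale,
where the critical exponent is exactly $1/2$. We do not decide
Problem~\ref{prob-cal} within the classes $C^\alpha$ with
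$1/2\leqslant\alpha<1$.

The approach has some resemblance to the work of Bagapsh, Fedorovskiy and Mazalov
\cite{BFM} on the Dirichlet problem for equations with \emph{constant} complex
coefficients. They split a solution into two components, each holomorphic in its
own complex structure, and apply Green's formula against high powers of $z$.
When the two structures have the same orientation, they obtain high-frequency
functionals that are small on all solutions at once, and these functionals
obstruct solvability. Similar functionals appear here in two places. First, we construct a
variable conductivity for which one such functional is exactly zero on all
solutions (Corollary~\ref{cor-runge}). Second, the construction itself is a
sequence of $\dbar$-problems for Fourier series with one-sided spectrum. Each of
them is obstructed by functionals of the same kind, and we cancel these by means
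of the component of the opposite orientation (Remark~\ref{rem-moments}). No
theorem of \cite{BFM} is needed in the proofs.

Several other ideas are borrowed. Making a solution vanish by passing to higher
and higher frequencies is due to Pli\'s \cite{Pli}, and Meshkov \cite{Mes} did a
similar exchange of frequencies in the plane for complex Schr\"odinger
potentials. In his setting the error is absorbed into the potential by division,
which is not possible for \eqref{eq-cond}. Daud\'e, Kamran and Nicoleau
\cite{DKN} derived non-uniqueness from a failure of unique continuation, for
anisotropic problems with partial data in dimension at least three. We also
recall an announcement (OpenAI, 2026) of a counterexample with bounded
measurable real conductivities in $\mathbb R^3$, which likewise uses such a
failure to multiply the conductivity by a square. We have not been able to check
that reference, and we use none of its results. Our passage to non-uniqueness
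with full data is specific to the plane. It relies on the classical Moutard
transformation, applied twice, see \cite{AN,GN}.

The paper is organized as follows. In Section~\ref{s:aux} we collect the
background material, state the main result, and derive it from the existence of
one special solution. This solution is constructed in Section~\ref{s:proof}, see
Theorem~\ref{thm-special}. Section~\ref{s:ucp} deals with unique continuation
and with approximation by solutions.

We write $D(z_0,r)$ for the open disk with center $z_0$ and radius $r$, and put
$\mathbb D=D(0,1)$. Planar Lebesgue measure is denoted by $m_2$. The norm
$\|h\|_{C^\alpha}$ is the sum of $\sup|h|$ and the $\alpha$-H\"older seminorm
of $h$. As usual, $\partial=\frac12(\partial_x-i\partial_y)$ and
$\dbar=\frac12(\partial_x+i\partial_y)$. We fix a function $\kappa\in
C^\infty(\mathbb R)$ with $0\leqslant\kappa\leqslant1$, equal to $1$ on
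$(-\infty,0]$ and to $0$ on $[1,\infty)$. The letters $C$ and $c$ denote
positive constants that may change from line to line.

\section{Background and auxiliary results}
\label{s:aux}

\subsection*{Solutions to the equation \eqref{eq-cond}}

From now on $\gamma$ is H\"older continuous. The equation \eqref{eq-cond} is a
real strongly elliptic $2\times2$ system, so all $\gamma$-harmonic functions are
of class $C^1$ by the Schauder theory (see \cite{Gia}, Chapter~III).

Let $*$ be the Hodge operator, $*dx=dy$, $*dy=-dx$. A function $u\in C^1$ is
$\gamma$-harmonic if and only if the form $\gamma\,{*du}$ is closed. Closedness
of a continuous $1$-form is understood in the sense of distributions. It is
equivalent to the local existence of primitives of class $C^1$.

Suppose that $dv=\gamma\,{*du}$, that is, $\partial v=-i\gamma\partial u$ and
$\dbar v=i\gamma\dbar u$. Put
\begin{equation}\label{eq-fg}
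f=u+iv,\qquad g=u-iv,\qquad \mu=\frac{1-\gamma}{1+\gamma}.
\end{equation}
Then $|\mu|<1$ and
$$
\partial f=(1+\gamma)\partial u,\quad \dbar f=(1-\gamma)\dbar u,\quad
\partial g=(1-\gamma)\partial u,\quad \dbar g=(1+\gamma)\dbar u.
$$
Hence
\begin{equation}\label{eq-sys}
\dbar f=\mu\,\dbar g,\qquad \partial g=\mu\,\partial f.
\end{equation}
Conversely, let $f,g\in C^1$ satisfy \eqref{eq-sys} with $|\mu|<1$, and define
$u$, $v$, $\gamma$ by \eqref{eq-fg}. Then $2\partial u=(1+\mu)\partial f$ and
$2i\partial v=(1-\mu)\partial f$, so $\partial v=-i\gamma\partial u$. In the
same way $\dbar v=i\gamma\dbar u$. Thus $u=(f+g)/2$ is $\gamma$-harmonic.

For $\mu=0$ this is the splitting of a harmonic function into its holomorphic
and antiholomorphic parts. For real $\gamma$ and $u$ one has $g=\overline f$,
whereas in the complex case $f$ and $g$ are two independent functions. The
system \eqref{eq-sys} is invariant under conformal changes of the variable. It
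is also invariant under a reflection of the plane combined with the interchange
of $f$ and $g$.

\subsection*{A transformation of the conductivity}

For $\gamma$-harmonic functions $u_1$ and $u_2$ put
$$
\eta(u_1,u_2)=\gamma\,(u_1\,{*du_2}-u_2\,{*du_1}).
$$
This form is closed, which is the differential version of Green's formula. The
next lemma is the composition of two Moutard transformations. We verify it
directly.

\begin{lemma}\label{lem-moutard}
Let $a$, $b$, $u$ be $\gamma$-harmonic in an open set. Suppose that there are
functions $\Theta$, $A$, $B$, $A_1$, $B_1$ of class $C^1$ in this set such that
$\Theta$ has no zeros and
\begin{gather*}
d\Theta=\eta(a,b),\qquad dA=\eta(a,u),\qquad dB=\eta(b,u),\\
dA_1=\eta(a,1),\qquad dB_1=\eta(b,1).
\end{gather*}
Put
\begin{equation}\label{eq-hat}
\widehat u=u+\frac{aB-bA}{\Theta},\qquad
\rho=1+\frac{aB_1-bA_1}{\Theta},\qquad
H=\frac{AB_1-A_1B}{\Theta}.
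\end{equation}
Then
\begin{equation}\label{eq-moutard}
\gamma\,{*(\rho\,d\widehat u-\widehat u\,d\rho)}=\gamma\,{*du}+dH.
\end{equation}
\end{lemma}

\begin{proof}
Let $P=B/\Theta$, $Q=-A/\Theta$, $P_1=B_1/\Theta$ and $Q_1=-A_1/\Theta$. Thus
$\widehat u=u+Pa+Qb$ and $\rho=1+P_1a+Q_1b$. By the definition of $\eta$ we have
$a\,dB-b\,dA=-u\,d\Theta$. Therefore $a\,dP+b\,dQ=-\widehat u\,d\Theta/\Theta$.
The same computation with $1$ in place of $u$ applies to $\rho$, and we get
$$
d\widehat u=du+P\,da+Q\,db-\widehat u\,\frac{d\Theta}{\Theta},\qquad
d\rho=P_1\,da+Q_1\,db-\rho\,\frac{d\Theta}{\Theta}.
$$
The terms with $d\Theta$ cancel in $\rho\,d\widehat u-\widehat u\,d\rho$. Hence
the left-hand side of \eqref{eq-moutard} equals
\begin{multline*}
\eta(1,u)+P\eta(1,a)+Q\eta(1,b)+P_1\eta(a,u)+Q_1\eta(b,u)+(P_1Q-PQ_1)\eta(a,b)\\
=\gamma\,{*du}+\frac{A\,dB_1+B_1\,dA-B\,dA_1-A_1\,dB}{\Theta}
-\frac{AB_1-A_1B}{\Theta^2}\,d\Theta.
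\end{multline*}
This is the right-hand side of \eqref{eq-moutard}.
\end{proof}

Where $\rho\neq0$, the identity \eqref{eq-moutard} says that $\widehat u/\rho$
is $\gamma\rho^2$-harmonic. If $a$ vanishes near the boundary of the domain,
then the transformation can be made trivial there. Such a function $a$ cannot be
a nonzero solution in the whole domain, so we allow it to have a pole. The pole
will be cancelled by a zero of $b$.

\subsection*{Main result and scheme of its proof}

\begin{theorem}\label{thm-main}
Let $G$ be a bounded domain in $\mathbb C$, let $K\subset G$ be a closed disk,
let $0<\alpha<1/2$, and let $\varepsilon>0$. Then there are pairwise distinct
conductivities $\gamma_s$, $s\in\mathbb D$, such that

\smallskip
1\textup) $\gamma_s\in C^\beta(\mathbb C)$ for every $\beta<1/2$, and
$\gamma_s=1$ outside $K$;

2\textup) $\|\gamma_s-1\|_{C^\alpha}<\varepsilon$;

3\textup) the map $\Lambda_{\gamma_s}$ does not depend on $s$.
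\end{theorem}

\begin{proof}
After a shift and a dilation we may assume that $K=\overline{\mathbb D}$. Choose
$R>1$ such that the closure of $D=D(0,R)$ lies in $G$.

We use the following fact, which is proved in Section~\ref{s:proof}
(Theorem~\ref{thm-special}). There exist a number $r\in(0,1)$, integers
$k>p\geqslant1$, a function $\mu$, and functions $f,g\in C^1(\mathbb
C\setminus\{0\})$ satisfying \eqref{eq-sys}, with these properties. The function
$\mu$ vanishes outside the annulus $r\leqslant|z|\leqslant1$, belongs to
$C^\beta$ for all $\beta<1/2$, and has arbitrarily small $C^\alpha$-norm.
Moreover,
\begin{align}
&f=g=0 &&\text{for}\quad |z|\geqslant1,\label{eq-out}\\
&f=(r/z)^k,\quad g=(r/\overline z)^p &&\text{for}\quad 0<|z|\leqslant r,\label{eq-in}\\
&|f|+|g|>0 &&\text{for}\quad 0<|z|<1.\label{eq-nonzero}
\end{align}
Put $\gamma=(1-\mu)/(1+\mu)$ and $a=(f+g)/2$. We take $\mu$ so small that
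$\|\gamma-1\|_{C^\alpha}<\min\{\varepsilon,1\}/2$. The function $a$ is
$\gamma$-harmonic in $\mathbb C\setminus\{0\}$ and vanishes for
$|z|\geqslant1$.

\smallskip
\emph{The function $b$.} The $\gamma$-harmonic functions in $D$ form an
infinite-dimensional space, since the Dirichlet problem is solvable. All of them
are harmonic near the origin. Imposing finitely many linear conditions, we find
a $\gamma$-harmonic function $b\not\equiv0$ in $D$ such that $b=O(|z|^{k+2})$
and $\nabla b=O(|z|^{k+1})$ as $z\to0$.

\smallskip
\emph{The primitives.} Let $u$ be $\gamma$-harmonic in $D$. The form
$\eta(a,u)$ is closed in $D\setminus\{0\}$ and vanishes for $|z|\geqslant1$. So
its period around the origin is zero, and it has a primitive $A$ in
$D\setminus\{0\}$ with $A=0$ for $|z|\geqslant1$. Let $B$ be the primitive of
$\eta(b,u)$ in $D$ with $B(0)=0$. For $u=1$ we denote these functions by $A_1$
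and $B_1$. For $u=b$ we denote the first of them by $\omega$.

By \eqref{eq-in}, as $z\to0$ the functions $a$, $A$, $A_1$ are $O(|z|^{-k})$ and
their gradients are $O(|z|^{-k-1})$. The functions $b$, $B$, $B_1$ are
$O(|z|^{k+2})$ and their gradients are $O(|z|^{k+1})$. Consequently the products
\begin{equation}\label{eq-products}
aB,\quad bA,\quad aB_1,\quad bA_1,\quad AB_1,\quad A_1B
\end{equation}
extend to functions of class $C^1(D)$. Since $\nabla\omega=O(|z|)$, so does
$\omega$. All these functions vanish for $|z|\geqslant1$.

\smallskip
\emph{The family $\gamma_s$.} Put $W=aB_1-bA_1$. For complex $s$ with small
modulus define
$$
\rho_s=1+\frac{sW}{1+s\omega},\qquad \gamma_s=\gamma\rho_s^2.
$$
Then $\rho_s\in C^1(\mathbb C)$, $\rho_s=1$ for $|z|\geqslant1$, and
$\rho_s\to1$ in the $C^1$-norm as $s\to0$. So there is $s_0>0$ such that for
$|s|<s_0$ we have $\re\rho_s>0$, the function $\gamma_s$ is a conductivity, and
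the properties 1) and 2) hold. At the end we rescale $s$ to range over $\mathbb
D$.

Let $u\in W^{1,2}(G)$ be $\gamma$-harmonic. Apply Lemma~\ref{lem-moutard} in
$D\setminus\{0\}$ with $sb$, $sB$, $sB_1$ in place of $b$, $B$, $B_1$, and with
$\Theta=1+s\omega$. Then $\rho=\rho_s$. By the properties of
\eqref{eq-products}, the functions $\widehat u$ and $H$ belong to $C^1(D)$, and
$\widehat u=u$ for $|z|\geqslant1$. Put $\widetilde u=\widehat u/\rho_s$ in $D$
and $\widetilde u=u$ in $G\setminus K$. By \eqref{eq-moutard},
$$
\gamma_s\,{*d\widetilde u}=\gamma\,{*du}+dH
$$
in $D\setminus\{0\}$, and by continuity in $D$. The right-hand side is closed in
$D$. Hence $\widetilde u$ is $\gamma_s$-harmonic in $G$, and $\widetilde u-u\in
W^{1,2}_0(G)$.

The integral in \eqref{eq-dn} does not change if we add an element of
$W^{1,2}_0(G)$ to $\varphi_1$. So we may assume that $\varphi_1$ vanishes near
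$K$. Outside $K$ we have $\gamma_s=\gamma$ and $\widetilde u=u$. Therefore
$\Lambda_{\gamma_s}=\Lambda_\gamma$, which is the property 3).

\smallskip
\emph{The functions $\gamma_s$ are distinct.} If $\gamma_s=\gamma_{s'}$, then
$\rho_s=\rho_{s'}$, and so $(s-s')W=0$. It remains to show that $W\not\equiv0$.

Put $v_a=(f-g)/(2i)$ and $v_b=-B_1$, so that $dv_a=\gamma\,{*da}$ and
$dv_b=\gamma\,{*db}$. Then $A_1=-v_a$, because both sides have the same
differential and vanish for $|z|\geqslant1$. The functions $f_b=b+iv_b$ and
$g_b=b-iv_b$ satisfy \eqref{eq-sys}, and
$$
fg_b-gf_b=2i(bv_a-av_b)=2iW.
$$
Suppose that $W\equiv0$. By \eqref{eq-nonzero} there is a function $\lambda\in
C^1(\mathbb D\setminus\{0\})$ with $f_b=\lambda f$ and $g_b=\lambda g$.
Substituting this into \eqref{eq-sys} we obtain
$$
(f-\mu g)\,\dbar\lambda=0,\qquad (g-\mu f)\,\partial\lambda=0.
$$
Since $|\mu|<1$, the two coefficients have no common zeros in $\mathbb
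D\setminus\{0\}$. Thus near each point $\lambda$ is holomorphic or
antiholomorphic. In particular it is real-analytic in $\mathbb D\setminus\{0\}$.
For $0<|z|<r$ both coefficients are nonzero, so $\lambda$ is constant there.
This constant is $0$, because $f_b$ is bounded near the origin and $f$ is not.
Hence $\lambda\equiv0$ and $b=0$ in $\mathbb D$. As $\gamma=1$ outside $\mathbb
D$, we have $\gamma\nabla b=\nabla b$ in $D$. So $b$ is harmonic in $D$, and
$b\equiv0$. This contradicts the choice of $b$.
\end{proof}

\begin{remark}\label{rem-dense}
The transformation $u\mapsto\widetilde u$ involves only the disk $D$, which may
be taken arbitrarily close to $K$. Let $\sigma$ be a conductivity in $G$ that is
constant near $K$, and let $\varepsilon$ be small. Then the same proof shows
that $\Lambda_{\sigma\gamma_s}$ does not depend on $s$. For $\sigma=1+i$ we get
examples in which both the conductivity and the permittivity are positive.

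Next, let $\sigma_0\in C^{1/2}(\overline G)$ be any conductivity and let $z_0\in
G$. The conductivities
$$
\sigma(z)=\sigma_0(z)-\kappa\big(\delta^{-1}|z-z_0|-1\big)
\big(\sigma_0(z)-\sigma_0(z_0)\big)
$$
are constant in $D(z_0,\delta)$ and satisfy
$\|\sigma-\sigma_0\|_{C^\alpha}=O(\delta^{1/2-\alpha})$ for $\alpha<1/2$. So
uniqueness fails in every $C^\alpha$-neighborhood of $\sigma_0$.
\end{remark}

\section{Theorem~\ref{thm-special} and its proof}
\label{s:proof}

In this section we construct the special solution used above.

\begin{theorem}\label{thm-special}
Let $0<\alpha<1/2$ and $\varepsilon>0$. There exist $r\in(1/2,1)$, integers
$k>p\geqslant1$, a function $\mu$ on $\mathbb C$, and functions $f,g\in
C^1(\mathbb C\setminus\{0\})$ such that

\smallskip
1\textup) $\mu=0$ outside the annulus $r\leqslant|z|\leqslant1$, $\mu\in
C^\beta(\mathbb C)$ for every $\beta<1/2$, and
$\|\mu\|_{C^\alpha}<\varepsilon$;

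2\textup) $f$ and $g$ satisfy \eqref{eq-sys} in $\mathbb C\setminus\{0\}$ and
have the properties \eqref{eq-out}--\eqref{eq-nonzero}.
\end{theorem}

We work on the cylinder $\Pi=\mathbb R\times(\mathbb R/2\pi\mathbb Z)$ with the
complex coordinate $w=t+i\theta$. Thus
$\partial=\frac12(\partial_t-i\partial_\theta)$ and
$\dbar=\frac12(\partial_t+i\partial_\theta)$. The solution will be glued from
layers. In each layer one of the two components keeps its frequency $k$, while
the frequency of the other is raised from $p<k$ to $q>k$.

Fix positive integers $p<k<q$ and put
\begin{equation}\label{eq-param}
\ell=\frac1{q-p},\qquad \delta=\frac{q-p}{k}=\frac1{k\ell}.
\end{equation}
We assume that $\delta\leqslant1/2$. Then $k/2\leqslant p$, $q\leqslant3k/2$ and
$1/k\leqslant\ell/2$. Until the end of the proof of Lemma~\ref{lem-layer} all
constants $C$ are absolute.

For $m=1,2$ let $\mathcal W_m$ be the Banach space of series with one-sided
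spectrum
$$
h=\sum_{j\geqslant mp}h_j(t)e^{ij\theta},
$$
where the $h_j\in C^1(\mathbb R)$ vanish outside $[0,\ell]$ and
$$
\|h\|_{(m)}=\frac1k\sum_j\,\sup_t\,e^{mkt}\big(j|h_j(t)|+|h_j'(t)|\big)<\infty.
$$
All frequencies here satisfy $j\geqslant k/2$. Hence every $h\in\mathcal W_m$
belongs to $C^1(\Pi)$, and
\begin{equation}\label{eq-point}
k|h|+|\nabla h|\leqslant Ck\,\|h\|_{(m)}\,e^{-mkt}.
\end{equation}
For the same reason $j+j'\leqslant4jj'/k$ for any two frequencies $j$ and $j'$.
Together with the Leibniz rule this gives
\begin{equation}\label{eq-prod}
h\widetilde h\in\mathcal W_2,\qquad
\|h\widetilde h\|_{(2)}\leqslant C\|h\|_{(1)}\|\widetilde h\|_{(1)}
\qquad\text{for}\quad h,\widetilde h\in\mathcal W_1.
\end{equation}

We begin with the linearized problem.

\begin{lemma}\label{lem-linear}
There is a linear map that assigns to each $F\in\mathcal W_2$ two functions
$\phi,\psi\in\mathcal W_1\cap C^2(\Pi)$ such that $\psi=0$ for
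$t\geqslant\ell/2$,
\begin{equation}\label{eq-linear}
-ke^{-kw}\,\dbar\phi+pe^{-p\overline w}\,\partial\psi=F,
\end{equation}
and, for both $h=\phi$ and $h=\psi$, we have $\partial h,\dbar h\in\mathcal W_1$
and
\begin{equation}\label{eq-linest}
k\|h\|_{(1)}+\|\partial h\|_{(1)}+\|\dbar h\|_{(1)}\leqslant\frac Ck\,\|F\|_{(2)}.
\end{equation}
\end{lemma}

\begin{proof}
In terms of $X=-ke^{-kw}\phi$ and $Y=-pe^{-p\overline w}\psi$ the equation
\eqref{eq-linear} reads $\dbar X-\partial Y=F$. For the Fourier coefficients it
takes the form
\begin{equation}\label{eq-modes}
(X_j'-jX_j)-(Y_j'+jY_j)=2F_j,\qquad j\geqslant2p.
\end{equation}
Put
$$
Z_j(t)=-2\int_t^\infty e^{-j(s-t)}F_j(s)\,ds.
$$
Then $Z_j\in C^2(\mathbb R)$ and $Z_j'-jZ_j=2F_j$. Moreover, $Z_j=0$ for
$t\geqslant\ell$, and $Z_j(t)=Z_j(0)e^{jt}$ for $t\leqslant0$. Define
\begin{align*}
X_j(t)&=Z_j(t)-Z_j(0)e^{jt}\big(\kappa(jt)+\tfrac12\kappa'(jt)\big),\\
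Y_j(t)&=-\tfrac12Z_j(0)e^{jt}\kappa'(jt).
\end{align*}
Both $X_j'-jX_j-2F_j$ and $Y_j'+jY_j$ are equal to
$-jZ_j(0)e^{jt}\big(\kappa'(jt)+\frac12\kappa''(jt)\big)$, so \eqref{eq-modes}
holds. Since $j\geqslant2p\geqslant k$, we have $1/j\leqslant\ell/2$. Thus $X_j$
vanishes outside $[0,\ell]$, and $Y_j$ vanishes outside
$[0,1/j]\subset[0,\ell/2]$.

Let $N_j=\sup_te^{2kt}(j|F_j|+|F_j'|)$, so that $\sum_jN_j=k\|F\|_{(2)}$. The
definition of $Z_j$ gives $|Z_j(t)|\leqslant2N_jj^{-2}e^{-2kt}$ for
$t\geqslant0$. The derivatives of $Z_j$ are estimated from the equation
$Z_j'=jZ_j+2F_j$. On $[0,1/j]$ we have $e^{jt}\leqslant e$ and
$e^{2kt}\leqslant e^2$. Therefore
$$
|X_j^{(\nu)}(t)|+|Y_j^{(\nu)}(t)|\leqslant CN_j\,j^{\nu-2}e^{-2kt},
\qquad \nu=0,1,2.
$$
Now put
$$
\phi=-\frac1k\sum_{j\geqslant2p}e^{kt}X_j(t)e^{i(j+k)\theta},\qquad
\psi=-\frac1p\sum_{j\geqslant2p}e^{pt}Y_j(t)e^{i(j-p)\theta}.
$$
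All frequencies in these series lie between $p$ and $2j$. The $\nu$-th
derivative of the $j$-th coefficient in either of them is at most
$Ck^{-1}N_jj^{\nu-2}e^{-kt}$, because $k/2\leqslant p\leqslant k\leqslant j$.
Summing over $j$ we obtain \eqref{eq-linest}. Finally, $\phi,\psi\in C^2(\Pi)$,
since their first derivatives belong to $\mathcal W_1$.
\end{proof}

\begin{remark}\label{rem-moments}
The numbers
$$
Z_j(0)=-\frac1\pi\int_\Pi F(w)\,e^{-jw}\,dt\,d\theta
$$
are the high-frequency functionals mentioned in Section~\ref{s:intro}. By
Green's formula they vanish on every $F$ of the form $\dbar X$ with compactly
supported $X$. So the holomorphic component alone cannot solve
\eqref{eq-linear}. The antiholomorphic component cancels the $j$-th of these
functionals within a layer of thickness $1/j$.
\end{remark}

The next lemma is the central step of the construction.

\begin{lemma}\label{lem-layer}
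There is an absolute constant $\delta_0\in(0,1/2)$ with the following property.
If $\delta\leqslant\delta_0$, then there exist $f,g\in C^2(\Pi)$ and $\mu\in
C^1(\Pi)$ that satisfy \eqref{eq-sys} and are such that
\begin{align}
&f=e^{-kw},\quad g=e^{-p\overline w},\quad\mu=0
&&\text{for}\quad t\leqslant0,\label{eq-left}\\
&f=e^{-k\ell}e^{-k(w-\ell)},\quad g=e^{-k\ell}e^{-q(\overline w-\ell)},\quad\mu=0
&&\text{for}\quad t\geqslant\ell.\label{eq-right}
\end{align}
Moreover, for $0\leqslant t\leqslant\ell$ we have $f\neq0$ and
\begin{gather}
|\mu|\leqslant C\delta,\qquad |\nabla\mu|\leqslant C\delta k,\label{eq-muest}\\
k(|f|+|g|)+|\nabla f|+|\nabla g|\leqslant Cke^{-kt}.\label{eq-fgest}
\end{gather}
\end{lemma}

\begin{proof}
If $\partial f\neq0$, then the system \eqref{eq-sys} holds with $\mu=\partial
g/\partial f$ precisely when
\begin{equation}\label{eq-quad}
\partial f\,\dbar f=\partial g\,\dbar g.
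\end{equation}
We solve this equation. Let $\chi(t)=\kappa(2t/\ell-1)$ and
$$
g_0=\chi\,e^{-p\overline w}+(1-\chi)\,e^{-k\ell}e^{-q(\overline w-\ell)}.
$$
We have $(k-p)\ell\leqslant1$ and $(q-k)\ell\leqslant1$. So for $0\leqslant
t\leqslant\ell$ both $e^{-p\overline w}$ and $e^{-k\ell}e^{-q(\overline
w-\ell)}$ have modulus at most $e^{1-kt}$. These two functions are
antiholomorphic, whence
$$
\partial g_0=\tfrac12\chi'(t)\big(e^{-p\overline w}-e^{-k\ell}e^{-q(\overline w-\ell)}\big).
$$
Here $|\chi'|\leqslant C\delta k$ and $|\chi''|\leqslant C\delta k^2$. The
function $\dbar g_0$ has only the frequencies $p$ and $q$. On $[0,\ell]$ its two
coefficients are at most $Cke^{-kt}$, and their derivatives are at most
$Ck^2e^{-kt}$. Consequently $\partial g_0\in\mathcal W_1$, the function
$F_0=\partial g_0\,\dbar g_0$ belongs to $\mathcal W_2$, and
\begin{equation}\label{eq-F0}
\|\partial g_0\|_{(1)}\leqslant C\delta k,\qquad
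\|F_0\|_{(2)}\leqslant C_1\delta k^2.
\end{equation}

For $F\in\mathcal W_2$ take $\phi$ and $\psi$ from Lemma~\ref{lem-linear} and
put
$$
f=e^{-kw}+\phi,\qquad g=g_0+\psi.
$$
These functions have the form required in \eqref{eq-left} and \eqref{eq-right}.
The function $\psi$ vanishes for $t\geqslant\ell/2$, and for $t\leqslant\ell/2$
we have $\partial g_0=0$ and $\dbar g_0=-pe^{-p\overline w}$. Therefore
\begin{align*}
\partial f\,\dbar f&=-ke^{-kw}\,\dbar\phi+\partial\phi\,\dbar\phi,\\
\partial g\,\dbar g&=F_0-pe^{-p\overline w}\,\partial\psi+\partial\psi\,\dbar\psi.
\end{align*}
By \eqref{eq-linear}, the equation \eqref{eq-quad} is equivalent to
\begin{equation}\label{eq-fixed}
F=F_0+\mathcal N(F),\qquad\text{where}\quad
\mathcal N(F)=\partial\psi\,\dbar\psi-\partial\phi\,\dbar\phi.
\end{equation}
By \eqref{eq-prod} and \eqref{eq-linest}, the quadratic map $\mathcal N$ acts in
$\mathcal W_2$, and
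$$
\|\mathcal N(F)-\mathcal N(\widetilde F)\|_{(2)}\leqslant
\frac{C_2}{k^2}\big(\|F\|_{(2)}+\|\widetilde F\|_{(2)}\big)\|F-\widetilde F\|_{(2)}.
$$
If $8C_1C_2\delta_0\leqslant1$, then the map $F\mapsto F_0+\mathcal N(F)$ is a
contraction of the ball $\|F\|_{(2)}\leqslant2C_1\delta k^2$ into itself. Let
$F$ be its fixed point. Then \eqref{eq-quad} holds on $\Pi$.

It follows from \eqref{eq-linest}, \eqref{eq-F0} and \eqref{eq-point} that
\begin{gather*}
k(|\phi|+|\psi|)+|\nabla\phi|+|\nabla\psi|+|\partial g|\leqslant C\delta ke^{-kt},\\
|\nabla\partial\phi|+|\nabla\partial g|\leqslant C\delta k^2e^{-kt}.
\end{gather*}
This gives \eqref{eq-fgest}. Decreasing $\delta_0$ if necessary, we also get
$$
|f|\geqslant\tfrac12e^{-kt},\qquad |\partial f|\geqslant\tfrac12ke^{-kt},\qquad
|\nabla\partial f|\leqslant Ck^2e^{-kt}.
$$
Hence $\mu=\partial g/\partial f$ belongs to $C^1(\Pi)$, vanishes for
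$t\notin(0,\ell)$, and satisfies \eqref{eq-muest}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-special}]
Let $k_n$ be the integer part of $n^2\log^2n$. Denote by $\ell_n$ and $\delta_n$
the quantities \eqref{eq-param} for $(p,k,q)=(k_{n-1},k_n,k_{n+1})$. For large
$n$ we have
\begin{equation}\label{eq-sizes}
\ell_n\asymp\frac1{n\log^2n},\qquad \delta_n\asymp\frac1n,\qquad
k_n\ell_n\asymp n.
\end{equation}
Take $N$ so large that $\delta_n\leqslant\delta_0$ for all $n\geqslant N$. Let
$f_n$, $g_n$, $\mu_n$ be the functions given by Lemma~\ref{lem-layer}. Put
$$
t_N=0,\quad t_{n+1}=t_n+\ell_n,\qquad c_N=1,\quad c_{n+1}=c_ne^{-k_n\ell_n}.
$$
By \eqref{eq-sizes}, the limit $T=\lim t_n$ is finite and tends to $0$ as
$N\to\infty$. Also $c_{n+1}\leqslant e^{-cn}$, so that $k_nc_n\to0$.

For $t_n\leqslant t\leqslant t_{n+1}$ define
$$
(f,g,\mu)(t,\theta)=
\begin{cases}
(c_nf_n,\,c_ng_n,\,\mu_n)(t-t_n,\theta)&\text{if $n-N$ is even},\\
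(c_ng_n,\,c_nf_n,\,\mu_n)(t-t_n,-\theta)&\text{if $n-N$ is odd}.
\end{cases}
$$
For $t\leqslant0$ put $f=e^{-k_Nw}$, $g=e^{-k_{N-1}\overline w}$ and $\mu=0$.
For $t\geqslant T$ put $f=g=\mu=0$. The system \eqref{eq-sys} holds in every
layer, by the symmetry noted in Section~\ref{s:aux}.

We check that the layers fit together. Let $n-N$ be even and put
$w'=w-t_{n+1}$. By \eqref{eq-right} for the $n$-th layer and \eqref{eq-left} for
the next one, both of them agree to second order on the circle $t=t_{n+1}$ with
the pair
$$
\big(c_{n+1}e^{-k_nw'},\ c_{n+1}e^{-k_{n+1}\overline{w'}}\big).
$$
For odd $n-N$ the same is true with $k_n$ and $k_{n+1}$ interchanged. So $f$ and
$g$ are of class $C^2$ for $t<T$. By \eqref{eq-fgest}, in the $n$-th layer they
and their gradients are at most $Ck_nc_n$, which tends to $0$. Therefore $f,g\in
C^1(\Pi)$, and \eqref{eq-sys} holds on all of $\Pi$. For $t<T$ at least one of
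$f$ and $g$ is nonzero.

The function $\mu$ is the sum of translated and reflected copies of the
functions $\mu_n$, and at each point at most one summand is nonzero. Hence
$\|\mu\|_{C^\beta}\leqslant2\sup_n\|\mu_n\|_{C^\beta}$. By \eqref{eq-muest} and
\eqref{eq-sizes},
$$
\|\mu\|_{C^\beta}\leqslant C\sup_{n\geqslant N}\delta_nk_n^\beta\leqslant
C\sup_{n\geqslant N}\,n^{2\beta-1}\log^{2\beta}n.
$$
For every $\beta<1/2$ the right-hand side is finite and tends to $0$ as
$N\to\infty$.

It remains to pass to the variable $z=re^w$, where $r=e^{-T}$. For large $N$ we
have $r>1/2$, so this conformal change distorts the H\"older norms of $\mu$ by
at most an absolute factor. The theorem follows, with $k=k_N$, $p=k_{N-1}$ and
$N$ large enough.
\end{proof}

Together with the argument of Section~\ref{s:aux}, this completes the proof of
Theorem~\ref{thm-main}.

\section{Unique continuation and approximation by solutions}
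\label{s:ucp}

We now turn to Problem~\ref{prob-ucp} and show that the exponent $1/2$ in
Theorem~\ref{thm-special} cannot be improved. The proof combines Carleman's
method with a regularization of the coefficient at a scale tied to the large
parameter. The latter device is familiar from the work of Colombini, De Giorgi
and Spagnolo \cite{CDS} on hyperbolic equations.

\begin{theorem}\label{thm-ucp}
Let $G$ be a bounded domain in $\mathbb C$.

\smallskip
1\textup) If a conductivity $\gamma$ is locally of class $C^{1/2}$ in $G$, then
every $\gamma$-harmonic function in $G$ that vanishes on a nonempty open set
vanishes identically.

\smallskip
2\textup) There is a conductivity $\gamma$, of class $C^\beta(\overline G)$ for
every $\beta<1/2$, for which this property fails.
\end{theorem}

\begin{proof}
We start with the second statement. After a shift and a dilation we may assume
that $1\in G\subset D(1,1/2)$. Take $\mu$, $f$, $g$ from
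Theorem~\ref{thm-special} with $\varepsilon<1/2$, and define $u$, $v$, $\gamma$
by \eqref{eq-fg}. Then $u$ is $\gamma$-harmonic in $G$ and vanishes on the
nonempty open set $G\setminus\overline{\mathbb D}$. If $u$ vanished in all of
$G$, then $v$ would be constant in $G$, and hence zero. This contradicts
\eqref{eq-nonzero}.

For the first statement it is enough to prove the following claim: if
$\overline{D(z_0,R)}\subset G$ and a $\gamma$-harmonic function $u$ vanishes in
$D(z_0,R)$, then it vanishes in a larger concentric disk. Indeed, by the claim
the interior of the zero set of $u$ has no boundary points in $G$.

Choose $v$ in a slightly larger disk so that $dv=\gamma\,{*du}$ and $v=0$ in
$D(z_0,R)$. In the variable $w=t+i\theta=\log((z-z_0)/R)$ we obtain functions
$f,g\in C^1$ that satisfy \eqref{eq-sys} for $|t|\leqslant2t_0$ and vanish for
$t\leqslant0$. Here $t_0\in(0,1)$, $\mu\in C^{1/2}$ and $|\mu|\leqslant m<1$.
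For large $\lambda$ let $\mu_\lambda$ be the mollification of $\mu$ at the scale
$1/\lambda$. For $|t|\leqslant t_0$ we have
\begin{equation}\label{eq-moll}
|\mu_\lambda|\leqslant m,\qquad |\mu-\mu_\lambda|\leqslant C\lambda^{-1/2},\qquad
|\nabla\mu_\lambda|\leqslant C\lambda^{1/2}.
\end{equation}

Let $0<\delta<t_0$. In the rest of the proof $C$ does not depend on $\delta$ and
$\lambda$, while $C_\delta$ does not depend on $\lambda$. Put
$\chi(t)=\kappa(2t/\delta-1)$, $\widetilde f=\chi f$, $\widetilde g=\chi g$, and
$$
P=\widetilde f-\mu_\lambda\widetilde g,\qquad
Q=\widetilde g-\mu_\lambda\widetilde f,\qquad
E=\lambda\big(|\widetilde f|+|\widetilde g|\big)+|\nabla\widetilde f|+|\nabla\widetilde g|.
$$
The functions $P$ and $Q$ are of class $C^1$ and vanish for $t\notin(0,\delta)$.
By \eqref{eq-sys},
$$
\dbar P=(\mu-\mu_\lambda)\,\dbar\widetilde g-\widetilde g\,\dbar\mu_\lambda+(f-\mu g)\,\dbar\chi,
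$$
and there is a symmetric formula for $\partial Q$. So \eqref{eq-moll} gives
\begin{gather}
|\dbar P|+|\partial Q|\leqslant C\lambda^{-1/2}E+
C_\delta\mathbf 1_{[\delta/2,\delta]}(t),\label{eq-err}\\
E\leqslant C\big(\lambda|P|+|\nabla P|+\lambda|Q|+|\nabla Q|\big).\label{eq-E}
\end{gather}

Let $\Phi(t)=\lambda(\delta-t)^2/\delta$, and let $\|h\|_\Phi$ be the norm of
$e^\Phi h$ in $L^2(\Pi)$. The operator $\mathcal D=\dbar-\frac12\Phi'$ has the
adjoint $\mathcal D^*=-\partial-\frac12\Phi'$, and $\mathcal D^*\mathcal
D-\mathcal D\mathcal D^*=\frac12\Phi''=\lambda/\delta$. Applying this to $e^\Phi
P$ we get
$$
\|\dbar P\|_\Phi^2=\|\partial P+\Phi'P\|_\Phi^2+\frac\lambda\delta\,\|P\|_\Phi^2.
$$
Since $|\Phi'|\leqslant2\lambda$ on $[0,\delta]$, it follows that
$$
\lambda\|P\|_\Phi+\|\nabla P\|_\Phi\leqslant
C\big(1+\sqrt{\lambda\delta}\,\big)\|\dbar P\|_\Phi.
$$
The same inequality holds for $\overline Q$ in place of $P$. We combine these
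two inequalities with \eqref{eq-err} and \eqref{eq-E}, and use that
$\Phi\leqslant\lambda\delta/4$ on $[\delta/2,\delta]$. This yields
$$
\|E\|_\Phi\leqslant C\big(\lambda^{-1/2}+\sqrt\delta\,\big)\|E\|_\Phi+
C_\delta\sqrt\lambda\,e^{\lambda\delta/4}.
$$
Fix $\delta$ so that $C\sqrt\delta\leqslant1/4$. Then for large $\lambda$ the
first term on the right can be absorbed into the left-hand side. On
$[0,\delta/4]$ we have $\Phi\geqslant9\lambda\delta/16$ and $E\geqslant|f|+|g|$.
Letting $\lambda\to\infty$ we conclude that $f=g=0$ for $t\leqslant\delta/4$.
The claim is proved.
\end{proof}

By duality, a failure of unique continuation produces a failure of Runge
approximation. In our example the annihilating functional is explicit.

\begin{corollary}\label{cor-runge}
Let $\mu$, $r$, $k$, $p$ be as in Theorem~\ref{thm-special}, with
$\varepsilon<1/2$, and let $\gamma=(1-\mu)/(1+\mu)$. Then every
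$\gamma$-harmonic function $u$ in a neighborhood of $\overline{\mathbb D}$
satisfies
\begin{equation}\label{eq-functional}
\int_0^{2\pi}u(re^{i\theta})\big(ke^{-ik\theta}+pe^{ip\theta}\big)\,d\theta=0.
\end{equation}
In particular, the function $z^k$ is $\gamma$-harmonic in $D(0,r)$, but it is
not a locally uniform limit there of such functions $u$.
\end{corollary}

\begin{proof}
In $D(0,r)$ we have $u=\sum_{j\geqslant0}c_jz^j+\sum_{j\geqslant1}d_j\overline
z^j$. The closed form $\eta(f+g,u)$ vanishes on the unit circle, so its integral
over a small circle centered at the origin is zero. By \eqref{eq-in} this
integral equals $4\pi(kr^kc_k+pr^pd_p)$, which is twice the left-hand side of
\eqref{eq-functional}. The relation $kr^kc_k+pr^pd_p=0$ is preserved under
locally uniform convergence in $D(0,r)$, and $z^k$ does not satisfy it.
\end{proof}

Theorem~\ref{thm-ucp} shows that a solution of the kind used in
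Section~\ref{s:aux} cannot exist for conductivities of class $C^{1/2}$. So our
method stops at this exponent, and the following question is left open by
Theorems~\ref{thm-ltv} and~\ref{thm-main}.

\begin{problem}
Is a complex conductivity of class $C^\alpha$, $1/2\leqslant\alpha<1$, in a
planar domain determined within this class by its Dirichlet-to-Neumann map?
\end{problem}

\end{document}
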